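\documentclass[12pt,a4paper]{amsproc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=29mm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{thmintro}{Theorem}
\renewcommand{\thethmintro}{\Alph{thmintro}}
\newtheorem{corintro}[thmintro]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rk}{rk}
\newcommand{\CC}{\mathbf C}
\newcommand{\ZZ}{\mathbf Z}
\newcommand{\PP}{\mathbf P}
\newcommand{\qq}{\mathbf q}
\newcommand{\ii}{\mathrm i}

\title[The unitary dual for polygonal buildings]{Parabolic bundles and the unitary dual\\ of groups acting on polygonal buildings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
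Let $G$ act properly and Weyl-transitively on a thick locally finite building of rank three, or more generally of polygonal type, and let $B$ be a chamber stabilizer. We classify the irreducible unitary representations of $G$ whose space of $B$-fixed vectors is non-zero and finite-dimensional. They are parametrized by stable parabolic bundles on the projective line, with weights given explicitly by the thickness. We also determine which multiplicities can occur for the rank two parabolic subalgebras of the Hecke algebra: in each dimension, the answer is a finite list of inequalities from quantum Schubert calculus. The results apply uniformly to $p$-adic groups of rank two and to hyperbolic Kac--Moody groups of rank three, including those with Kazhdan's property (T).
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a thick locally finite building of type $(W,S)$ with thickness vector $\qq=(q_s)_{s\in S}$. Let $G$ be a locally compact group with a proper, continuous, Weyl-transitive action on $X$, and let $B$ be a chamber stabilizer. Caprace, Lou\'e and Thom \cite{CLT} proved that $\mathcal H\mapsto\mathcal H^B$ is a bijection from the irreducible unitary representations of $G$ with $\mathcal H^B\neq0$ to the irreducible unitary modules of the Hecke algebra $\CC_\qq[W]$, both taken up to equivalence. This extends a theorem of Barbasch and Moy \cite{BM} to all types. It leaves the problem of finding those modules.

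In affine type this is a part of the unitarity problem for $p$-adic groups. For buildings of rank three, the relevant groups were treated one at a time, see \cite{Tadic,SallyTadic,Muic}. That work relies on the principal series, and hence on the translation subgroup of $W$. In right-angled type, $\CC_\qq[W]$ is isomorphic to the group algebra of $W$, see \cite{CKL}. For an irreducible $2$-spherical type that is neither spherical nor affine, some unitary modules are known, such as the geometric module of \cite{CLT} in large thickness. To our knowledge there is no classification for any such type.

We give one for the following class. A Coxeter system is \textbf{polygonal} if $S=\{s_i\mid i\in\ZZ/n\}$ with $n\geq3$, and $s_is_j$ has infinite order unless $j\in\{i-1,i,i+1\}$. We write $m_i\in[2,\infty]$ for the order of $s_is_{i+1}$. Every Coxeter system of rank three is polygonal, and so is the type of every Fuchsian building. We call a unitary representation of $G$ \textbf{$B$-admissible} if $0<\dim\mathcal H^B<\infty$.

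The thickness enters only through certain angles. For $s\neq t$ such that $m=m_{s,t}$ is finite, and $1\leq j<m/2$, define $\theta_j(s,t)\in(0,\pi/2)$ by
\begin{equation}\label{eq:angle}
\cos^2\theta_j(s,t)=\frac{q_s+q_t+2\sqrt{q_sq_t}\cos(2\pi j/m)}{(1+q_s)(1+q_t)}.
\end{equation}
Let $\Sigma_{s,t}$ consist of $1$, of the numbers $e^{\pm2\ii\theta_j(s,t)}$, and of $-1$ if $m$ is even. If $m_{s,t}=\infty$, let $\Sigma_{s,t}$ be the whole unit circle. In polygonal type we set $\Sigma_i=\Sigma_{s_i,s_{i+1}}$.

Fix real points $x_1<\dots<x_n$ on the Riemann sphere $\PP$. Let $\mathcal M(\qq)$ be the set of isomorphism classes of stable parabolic bundles of degree zero on $(\PP,x_1,\dots,x_n)$ whose weights $a$ at $x_i$ satisfy $e^{2\pi\ii a}\in\Sigma_i$. Complex conjugation combined with duality gives an involution $E\mapsto E^\dagger$ of this set, see \S\ref{sec:mirror}.

\begin{thmintro}\label{thm:A}
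Suppose that $(W,S)$ is polygonal. Up to equivalence, the irreducible $B$-admissible unitary representations of $G$ are the following, without repetition.
\begin{enumerate}[label=(\roman*)]
\item For each unordered pair $\{E,E^\dagger\}$ in $\mathcal M(\qq)$ with $E\neq E^\dagger$, one representation, with $\dim\mathcal H^B=2\rk E$.
\item For each $E\in\mathcal M(\qq)$ with $E=E^\dagger$, two representations, with $\dim\mathcal H^B=\rk E$.
\end{enumerate}
\end{thmintro}

We say that these representations are of the \textbf{first} and \textbf{second kind} respectively. The next result makes the classification numerical.

Let $(e_s)_{s\in S}$ be the standard generators of $\CC_\qq[W]$, and let $H_i$ be the subalgebra generated by $e_{s_i}$ and $e_{s_{i+1}}$. A \textbf{local type} of dimension $d\geq1$ is a tuple $\mu=(\mu_i)$, where $\mu_i$ is a class of $d$-dimensional unitary $H_i$-modules, such that $e_{s_i}$ has the same trace on $\mu_{i-1}$ and $\mu_i$. Every $B$-admissible representation has a local type, obtained by restricting $\mathcal H^B$. Set
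\[
u_s=\frac{2e_s+1-q_s}{1+q_s}.
\]
Let $C_i(\mu)\subset\mathrm U(d)$ be the conjugacy class of $u_{s_i}u_{s_{i+1}}$ acting on $\mu_i$, and let $\alpha_i(z)$ be the multiplicity of its eigenvalue $z$.

\begin{thmintro}\label{thm:B}
Suppose that $(W,S)$ is polygonal. For a local type $\mu$ of dimension $d$, the following are equivalent.
\begin{enumerate}[label=(\roman*)]
\item Some $B$-admissible unitary representation of $G$ has local type $\mu$.
\item There are matrices $g_i\in C_i(\mu)$ with $g_1\cdots g_n=1$.
\item The classes $C_i(\mu)$ satisfy the inequalities \eqref{eq:horn} of \S\ref{sec:horn}.
\end{enumerate}
Moreover, $\mu$ is the local type of an irreducible representation of the second kind if and only if the $g_i$ in (ii) can be chosen to act irreducibly. In that case, these representations are parametrized by a manifold of real dimension
\[
N(\alpha)=1-d^2+\frac12\sum_{i=1}^n\Big(d^2-\sum_z\alpha_i(z)^2\Big).
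\]
\end{thmintro}

Thus, for fixed multiplicities, existence is decided by finitely many linear inequalities in the angles \eqref{eq:angle}. For hyperbolic triangle types, the threshold for property (T) studied in \cite{CLT} is a simple instance, see Example~\ref{ex:threshold}.

The class $C_i(\mu)$ does not distinguish the symmetric character $e_s\mapsto q_s$ of $H_i$ from the alternating character $e_s\mapsto-1$. This has the following consequence.

\begin{corintro}\label{cor:signs}
In polygonal type, suppose that a local type $\mu$ occurs in a unitary representation, and that each $\mu_i$ contains the symmetric character at least $k$ times. Replace $k$ of these copies by the alternating character in every $\mu_i$. Then the resulting local type also occurs.
\end{corintro}

In affine type the dimensions of the irreducible modules are bounded. The next statement shows how different the hyperbolic case is.

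\begin{thmintro}\label{thm:D}
Suppose that $(W,S)$ has rank three, that $3\leq m_i<\infty$ for all $i$, and that some $m_i$ differs from $3$. Then for every $k\in\{1,2,\dots,\infty\}$, the group $G$ has an irreducible unitary representation with $\dim\mathcal H^B=3k$.
\end{thmintro}

These results fall short of a description of the whole unitary dual in two ways. The method is two-dimensional and does not apply to general Coxeter types. Also, we do not classify the representations with $\dim\mathcal H^B=\infty$, and we do not prove that they are limits of $B$-admissible ones.

Our starting point is that the $u_s$ are involutions, so that only the spectra of the products $u_su_t$ depend on $\qq$. Algebraically, this places the Hecke algebra among the deformations of Etingof--Rains \cite{ER}; their relation with local systems in the affine case was studied in \cite{EOR}. Theorem~\ref{thm:A} combines the unitary form of this observation with \cite{CLT} and the Mehta--Seshadri theorem \cite{MS}. In Theorem~\ref{thm:B}, the equivalence of (ii) and (iii) is due to Agnihotri--Woodward \cite{AW} and Belkale \cite{Belkale}. What we have to prove is that (ii) implies (i). This is a statement in the spirit of the real convexity theorem of O'Shea--Sjamaar \cite{OS}. An analogue for anti-linear involutions is due to Falbel--Wentworth \cite{FW}, and real forms of the Narasimhan--Seshadri correspondence are studied in \cite{BGH}.

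Theorems~\ref{thm:A} and~\ref{thm:B} are proved below for unitary $\CC_\qq[W]$-modules with arbitrary positive real parameters. The statements about $G$ then follow from the bijection of \cite{CLT}, since a finite-dimensional unitary module is a sum of irreducible ones.

\section{Hecke algebras}

\subsection{Unitary modules and involutions}

Let $(W,S)$ be any Coxeter system of finite rank, and let the $q_s$ be positive reals, equal for conjugate generators. The $*$-algebra $\CC_\qq[W]$ has self-adjoint generators $e_s$, subject to $(e_s-q_s)(e_s+1)=0$ and to the Artin relations. A \textbf{unitary module} is a $*$-representation on a Hilbert space.

\begin{proposition}\label{prop:involutions}
A unitary $\CC_\qq[W]$-module is the same thing as a family $(u_s)_{s\in S}$ of unitary involutions such that the spectrum of $u_su_t$ lies in $\Sigma_{s,t}$ for all $s\neq t$.
\end{proposition}

\begin{proof}
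The quadratic relation says that $u_s^2=1$, and $u_s$ is self-adjoint if and only if $e_s$ is. It remains to compare, for a pair with $m=m_{s,t}<\infty$, the Artin relation with the spectral condition. Each is the vanishing of an element of the $C^*$-algebra generated by $u_s$ and $u_t$. We may therefore assume that this pair acts irreducibly.

An irreducible unitary representation of the infinite dihedral group has dimension one or two. In dimension one, the Artin relation always holds if $m$ is even, and it amounts to $u_su_t=1$ if $m$ is odd. This is the spectral condition.

In dimension two, the operators $E_s=(1+u_s)/2=(1+e_s)/(1+q_s)$ and $E_t$ project onto lines at an angle $\theta\in(0,\pi/2)$. The eigenvalues of $u_su_t$ are $e^{\pm2\ii\theta}$, and $\theta$ determines the representation. We have
\[
\cos^2\theta=\tr(E_sE_t)=\frac{q_s+q_t+\tr(e_se_t)}{(1+q_s)(1+q_t)}.
\]
The irreducible two-dimensional modules of the dihedral Hecke algebra are those with $\tr(e_se_t)=2\sqrt{q_sq_t}\cos(2\pi j/m)$ for some $1\leq j<m/2$, see \cite[\S8.3]{GP}. Hence the Artin relation holds exactly when $\theta$ is one of the angles \eqref{eq:angle}.
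\end{proof}

\begin{lemma}\label{lem:type}
A pair $(u,v)$ of unitary involutions of $\CC^d$ is determined up to unitary equivalence by the conjugacy class of $uv$ and the traces of $u$ and $v$.
\end{lemma}

\begin{proof}
The non-real eigenvalues of $uv$ give the two-dimensional summands, on which $u$ and $v$ have trace zero. Let $n_{\epsilon\eta}$ be the multiplicity of the character $(u,v)\mapsto(\epsilon,\eta)$. The eigenvalues $1$ and $-1$ of $uv$ have multiplicities $n_{++}+n_{--}$ and $n_{+-}+n_{-+}$. Finally,
\[
\tr u+\tr v=2(n_{++}-n_{--}),\qquad \tr u-\tr v=2(n_{+-}-n_{-+}).\qedhere
\]
\end{proof}

\section{Parabolic bundles}

\subsection{Stability and flat connections}

Set $D=\{x_1,\dots,x_n\}$ and $\PP^*=\PP\setminus D$. We use the metric description of parabolic bundles, see \cite{Simpson}. A \textbf{parabolic bundle} is a holomorphic vector bundle $E$ on $\PP^*$ with a Hermitian metric that is flat near $D$. A morphism is a holomorphic bundle map that is bounded near $D$. The orders of growth of sections recover the usual data of a bundle on $\PP$ with weighted flags at $D$.

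The weights at $x_i$ are the arguments, divided by $2\pi$, of the eigenvalues of the local holonomy. We write $\alpha=(\alpha_i(z))$ for the \textbf{multiplicities} of these eigenvalues. The (parabolic) \textbf{degree} is $\frac{\ii}{2\pi}\int\tr F$, where $F$ is the curvature. A parabolic bundle of degree zero is \textbf{semistable} (resp.\ \textbf{stable}) if its non-zero proper parabolic subbundles have degree $\leq0$ (resp.\ $<0$).

We need the following standard facts. They are due to Narasimhan--Seshadri \cite{NS} and Mehta--Seshadri \cite{MS}; for genus zero see also \cite{Belkale,Biquard,Simpson}.

\begin{theorem}\label{thm:MS}
\begin{enumerate}[label=(\roman*)]
\item The semistable parabolic bundles of degree zero form an abelian category of finite length, whose simple objects are the stable ones. Exact sequences are exact on fibres over $\PP^*$, and multiplicities are additive.
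\item Flat unitary bundles on $\PP^*$, with all parallel maps as morphisms, form a category equivalent to that of direct sums of stable parabolic bundles of degree zero.
\item In a holomorphic family with fixed multiplicities and degree zero, the members that are not stable (resp.\ not semistable) form a closed analytic subset of the base.
\item The stable bundles of rank $d$, degree zero and multiplicities $\alpha$ form a complex manifold $\mathcal M_\alpha$ of dimension $N(\alpha)$, if there are any. The correspondence in (ii) is a homeomorphism from the space of classes of irreducible unitary holonomy representations with these multiplicities onto $\mathcal M_\alpha$.
\end{enumerate}
\end{theorem}

\begin{lemma}\label{lem:affine}
Let $E_0$ and $E_1$ be parabolic bundles with the same multiplicities and degree. Then $E_1$ is isomorphic to $(E_0,\bar\partial+a)$ for some $a\in\Omega^{0,1}(\End E_0)$ with compact support in $\PP^*$.
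\end{lemma}

\begin{proof}
The local holonomies are conjugate, so there is a parallel isometry from $E_0$ to $E_1$ over small punctured discs around $D$. The only obstruction to extending it to a smooth isometry over the rest of $\PP^*$ lies in $\pi_1(\mathrm U(d))=\ZZ$. It is the relative first Chern number, which by Chern--Weil theory is the difference of the degrees. So an extension exists, and we use it to pull back the holomorphic structure of $E_1$.
\end{proof}

\subsection{Hermitian structures}\label{sec:mirror}

Let $\sigma$ be complex conjugation on $\PP$. Its fixed circle is cut by $D$ into arcs $I_1,\dots,I_n$, where $I_i$ joins $x_{i-1}$ to $x_i$.

For a parabolic bundle $E$, let $E^\dagger_x$ be the space of conjugate-linear forms on $E_{\sigma x}$, with the dual metric. A section $\phi$ of $E^\dagger$ is holomorphic if $x\mapsto\phi(x)(f(\sigma x))$ is holomorphic for each local holomorphic section $f$ of $E$. The functor $E\mapsto E^\dagger$ is an exact duality on the category of Theorem~\ref{thm:MS}(i). It turns holomorphic families into anti-holomorphic ones. If $E$ is flat unitary, the metric identifies $E^\dagger$ with the flat bundle $\sigma^*E$. In particular $\dagger$ inverts the local holonomy classes, so it preserves $\mathcal M(\qq)$.

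A \textbf{Hermitian structure} on $E$ is a family of sesquilinear pairings
\[
\varphi_x\colon E_x\times E_{\sigma x}\to\CC,\qquad \varphi_{\sigma x}(f,e)=\overline{\varphi_x(e,f)},
\]
that defines an isomorphism of parabolic bundles $E\to E^\dagger$. For $x\in I_i$, the pairing $\varphi_x$ is a non-degenerate Hermitian form on $E_x$. Its positive index minus its negative index is constant on $I_i$. We call these $n$ integers the \textbf{signatures} of $\varphi$.

\begin{lemma}\label{lem:witt}
Let $E$ be semistable of degree zero, with a Hermitian structure $\varphi$. Then there is a direct sum of stable bundles of degree zero that has the multiplicities of $E$, and carries a Hermitian structure with the signatures of $\varphi$.
\end{lemma}

\begin{proof}
We argue by induction on the rank. Let $F\subseteq E$ be a simple subobject, and let $F^\perp$ be the kernel of the surjection $E\to E^\dagger\to F^\dagger$. The restriction $F\to F^\dagger$ is either an isomorphism or zero.

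In the first case, $E=F\oplus F^\perp$ is an orthogonal decomposition, and we apply the induction hypothesis to $F^\perp$.

In the second case $F\subseteq F^\perp$, and $\varphi$ induces a Hermitian structure on $F^\perp/F$. Its signatures are those of $\varphi$, because $F_x$ is an isotropic subspace of $E_x$ for real $x$. Apply the induction hypothesis to $F^\perp/F$, and add the bundle $F\oplus F^\dagger$ with its hyperbolic Hermitian structure, whose signatures vanish. Since $E/F^\perp\cong F^\dagger$, the multiplicities are those of $E$.
\end{proof}

\begin{lemma}\label{lem:polar}
Let $E$ be a flat unitary bundle with a Hermitian structure $\varphi$, and let $V$ be its space of parallel sections over the upper half-plane. There are unitary involutions $u_1,\dots,u_n$ of $V$ such that $\tr u_i$ is the signature of $\varphi$ on $I_i$, and $u_iu_{i+1}$ is the holonomy of a simple loop around $x_i$. These products generate the holonomy group.
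\end{lemma}

\begin{proof}
Let $V'$ be the space of parallel sections over the lower half-plane, and let $\iota_i\colon V\to V'$ be the unitary map given by continuation across $I_i$. The operators $\iota_i^{-1}\iota_{i+1}$ are holonomies around the points $x_i$, and they generate the holonomy group.

By Theorem~\ref{thm:MS}(ii), the morphism $\varphi$ is parallel. Hence there is an invertible map $\beta\colon V\to V'$ with $\varphi(e,f)=\langle\beta e,f\rangle$ for $e\in V$ and $f\in V'$. For $x\in I_i$, the form $\varphi_x$ on $E_x\cong V$ is represented by $h_i=\iota_i^{-1}\beta$. Thus $h_i$ is self-adjoint, and $h_i^2=h_i^*h_i=\beta^*\beta$ does not depend on $i$. Set
\[
u_i=h_i(\beta^*\beta)^{-1/2}.
\]
This is the sign of $h_i$, so it is a unitary involution with the required trace. As $\beta^*\beta$ commutes with every $h_i$, we obtain $u_iu_{i+1}=h_ih_{i+1}^{-1}=\iota_i^{-1}\iota_{i+1}$.
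\end{proof}

\subsection{The inequalities}\label{sec:horn}

Let $C_1,\dots,C_n$ be conjugacy classes in $\mathrm U(d)$ whose determinants have product $1$. Choose $z_i\in\CC$ with $z_i^d=\det C_i$ and $z_1\cdots z_n=1$. Write the eigenvalues of $z_i^{-1}C_i$ as $e^{2\pi\ii\lambda_{i,k}}$, where
\[
\lambda_{i,1}\geq\dots\geq\lambda_{i,d}\geq\lambda_{i,1}-1
\qquad\text{and}\qquad\sum_k\lambda_{i,k}=0.
\]
For $0<r<d$ and $K=\{k_1<\dots<k_r\}\subset\{1,\dots,d\}$, consider the Schubert variety of $r$-dimensional subspaces $U\subset\CC^d$ with $\dim(U\cap\CC^{k_a})\geq a$ for all $a$. The Gromov--Witten number $\langle K_1,\dots,K_n\rangle_e$ counts the maps of degree $e$ from $\PP$ to the Grassmannian that send each $x_i$ into a general translate of the Schubert variety of $K_i$. It is zero by convention when the expected dimension of the space of such maps is not zero.

\begin{theorem}[{\cite{AW,Belkale}}]\label{thm:horn}
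There exist $g_i\in C_i$ with $g_1\cdots g_n=1$ if and only if
\begin{equation}\label{eq:horn}
\sum_{i=1}^n\sum_{k\in K_i}\lambda_{i,k}\leq e
\qquad\text{whenever }\langle K_1,\dots,K_n\rangle_e\neq0.
\end{equation}
\end{theorem}

For a local type $\mu$, the determinant of $u_{s_i}$ is the same sign on $\mu_{i-1}$ and on $\mu_i$. Hence the determinants of the $C_i(\mu)$ have product $1$, and Theorem~\ref{thm:horn} applies to them.

\section{Unitary modules in polygonal type}

Throughout this section $(W,S)$ is polygonal, and we write $u_i=u_{s_i}$.

\subsection{Irreducible modules}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Let $\Gamma$ be the free product of $n$ groups of order two, with generators $r_1,\dots,r_n$. It is the orbifold fundamental group of $\PP^*/\sigma$. Its subgroup $\Gamma^+$ of even words is $\pi_1(\PP^*)$, based on $I_1$. The element $r_ir_{i+1}$ is a loop around $x_i$, and $\sigma$ acts on $\Gamma^+$ as conjugation by $r_1$.

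By Proposition~\ref{prop:involutions}, the unitary $\CC_\qq[W]$-modules are the unitary representations of $\Gamma$ in which each $r_ir_{i+1}$ has spectrum in $\Sigma_i$. There is no other condition, because $(W,S)$ is polygonal. By Theorem~\ref{thm:MS}(ii), the finite-dimensional irreducible unitary representations $\rho$ of $\Gamma^+$ with this spectral property correspond to the points of $\mathcal M(\qq)$. Under this correspondence $\rho\mapsto\rho^{r_1}$ becomes $E\mapsto E^\dagger$.

We now apply Clifford theory to the index two subgroup $\Gamma^+$. If $\rho\not\cong\rho^{r_1}$, the induced representation of $\Gamma$ is irreducible and restricts to $\rho\oplus\rho^{r_1}$. It satisfies the spectral conditions, since $\Sigma_i$ is stable under inversion. If $\rho\cong\rho^{r_1}$, a unitary intertwiner has scalar square, so exactly two of its multiples are involutions. They give two extensions of $\rho$ to $\Gamma$, which are inequivalent by Schur's lemma. By Frobenius reciprocity, every finite-dimensional irreducible module arises in one of these ways, from a unique orbit $\{\rho,\rho^{r_1}\}$.
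\end{proof}

The two modules in case (ii) are exchanged by the Iwahori--Matsumoto involution $u_s\mapsto-u_s$, while the modules in case (i) are fixed by it.

\subsection{Existence of modules with a given local type}

The following proposition is the main step. The idea is that the holomorphic structures compatible with a given Hermitian structure form a real form of the affine space of all holomorphic structures. They therefore cannot all be unstable, unless every holomorphic structure is.

\begin{proposition}\label{prop:real}
Let $\mu$ be a local type, with multiplicities $\alpha$. Suppose that there is a semistable (resp.\ stable) parabolic bundle of degree zero with multiplicities $\alpha$. Then there is one carrying a Hermitian structure whose signature on $I_i$ is the trace of $u_i$ on $\mu_i$, for all $i$.
\end{proposition}

\begin{proof}
We first construct a smooth bundle with a symmetry. Represent the action of $(u_i,u_{i+1})$ on $\mu_i$ by unitary involutions $(a_i,b_i)$ of $\CC^d$. The involutions $b_{i-1}$ and $a_i$ have the same trace, and Grassmannians are connected. So there is a smooth family $u(x)$ of unitary involutions on $I_i$, equal to $b_{i-1}$ near $x_{i-1}$ and to $a_i$ near $x_i$. Extend $u$ to disjoint $\sigma$-invariant neighbourhoods of the arcs in $\PP^*$, so that $u\circ\sigma=u$ and $u$ remains locally constant near $D$.

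Let $E$ be obtained by gluing the trivial Hermitian bundles over the two half-planes, slightly enlarged, by the rule $(x,v)_+=(x,u(x)v)_-$. Since $u^2=1$, the formula
\[
\tilde\sigma(x,v)_\pm=(\sigma x,v)_\mp
\]
defines an involution of $E$ covering $\sigma$. It is linear and unitary on fibres, and it acts by $u(x)$ on the fibre over $x\in I_i$.

Near $x_i$ the transition functions are locally constant. They define a $\tilde\sigma$-invariant flat unitary connection there, with holonomy conjugate to $a_ib_i$. Extend these connections to a unitary connection on $E$ and average it under $\tilde\sigma$. Call the result $\nabla_0$. Its $(0,1)$-part $\bar\partial_0$ makes $E$ a parabolic bundle with multiplicities $\alpha$. Its degree is zero, because the trace of the curvature is $\sigma$-invariant and $\sigma$ reverses the orientation.

\medskip
Next, let $\nabla$ be any $\tilde\sigma$-invariant unitary connection that agrees with $\nabla_0$ near $D$. We claim that
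\[
\varphi_x(e,f)=\langle e,\tilde\sigma f\rangle
\]
is a Hermitian structure on $(E,\nabla^{0,1})$. The symmetry of $\varphi$ holds because $\tilde\sigma$ is a unitary involution. Let $e$ and $f$ be holomorphic sections near $x$ and $\sigma x$. As $\sigma$ is anti-holomorphic and $\nabla$ is invariant, the section $f'=\tilde\sigma\circ f\circ\sigma$ satisfies $\nabla^{1,0}f'=0$. Hence
\[
\bar\partial\langle e,f'\rangle=\langle\nabla^{0,1}e,f'\rangle+\langle e,\nabla^{1,0}f'\rangle=0.
\]
So $\varphi$ defines a holomorphic isometry $E\to E^\dagger$, which proves the claim. The signature of $\varphi$ on $I_i$ is $\tr a_i$, as required.

\medskip
It remains to choose $\nabla$ so that $(E,\nabla^{0,1})$ is semistable (resp.\ stable). Let $\mathcal A$ be the space of compactly supported $1$-forms on $\PP^*$ with values in the skew-Hermitian endomorphisms of $E$. The map $A\mapsto A^{0,1}$ identifies $\mathcal A$ with the complex vector space of compactly supported elements of $\Omega^{0,1}(\End E)$. Multiplication by $\ii$ corresponds, up to sign, to the Hodge star on $\mathcal A$. The involution of $\mathcal A$ induced by $\tilde\sigma$ anticommutes with the Hodge star, so it is conjugate-linear.

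By hypothesis and Lemma~\ref{lem:affine}, there is a compactly supported $a$ such that $(E,\bar\partial_0+a)$ is semistable (resp.\ stable). Write $a=a'+\ii a''$ with $a'$ and $a''$ fixed by the involution, and consider
\[
E_\zeta=(E,\bar\partial_0+a'+\zeta a''),\qquad\zeta\in\CC.
\]
This is a holomorphic family of parabolic bundles of degree zero, constant near $D$. By Theorem~\ref{thm:MS}(iii), the set of $\zeta$ for which $E_\zeta$ is not semistable (resp.\ not stable) is a closed analytic subset of $\CC$. It does not contain $\ii$, so it is discrete. Choose a real $\zeta$ outside it. Then $a'+\zeta a''$ is fixed by the involution, so $E_\zeta$ comes from an invariant unitary connection.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
If (i) holds, then (ii) holds with $g_i=u_iu_{i+1}$. The equivalence of (ii) and (iii) is Theorem~\ref{thm:horn}.

Assume (ii). The $g_i$ define a flat unitary bundle, hence a semistable parabolic bundle of degree zero with multiplicities $\alpha$. Proposition~\ref{prop:real} provides such a bundle with a Hermitian structure whose signatures are the traces prescribed by $\mu$. By Lemma~\ref{lem:witt} and Theorem~\ref{thm:MS}(ii), we may take it to be flat unitary. Lemma~\ref{lem:polar} then gives unitary involutions $u_i$ with those traces and with $u_iu_{i+1}\in C_i(\mu)$. The orientation of the loops is immaterial here, since $C_i(\mu)$ is stable under inversion. By Proposition~\ref{prop:involutions} the $u_i$ define a unitary module, and by Lemma~\ref{lem:type} its local type is $\mu$. This proves (i).

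If the $g_i$ act irreducibly, we use the stable case of Proposition~\ref{prop:real} and omit Lemma~\ref{lem:witt}. The products $u_iu_{i+1}$ then act irreducibly, so the module is irreducible of the second kind. The converse is clear from the proof of Theorem~\ref{thm:A}.

Finally, $\dagger$ is an anti-holomorphic involution of $\mathcal M_\alpha$. Its fixed set, when non-empty, is a manifold of real dimension $N(\alpha)$ by Theorem~\ref{thm:MS}(iv). Over this set, the space of intertwiners from $\rho$ to $\rho^{r_1}$ is a line that depends continuously on $\rho$. Its two involutions therefore make the modules of the second kind into a double cover of the fixed set. The traces of the $u_i$ are integers, so the local type is locally constant on this cover by Lemma~\ref{lem:type}. The modules of local type $\mu$ thus form a union of its components.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:signs}]
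The replacement lowers the trace of $u_i$ by $2k$ on both $\mu_{i-1}$ and $\mu_i$, so the result is a local type. It does not change the classes $C_i(\mu)$, and Theorem~\ref{thm:B} applies.
\end{proof}

\subsection{Modules of large dimension}

The proof of Theorem~\ref{thm:D} uses a version of the geometric module with operator coefficients. Algebraic constructions of this kind appear in \cite{Chen}.

\begin{proof}[Proof of Theorem~\ref{thm:D}]
By Feit--Higman \cite{FH}, each $m_i$ lies in $\{3,4,6,8\}$. We may therefore assume that the order of $s_2s_3$ is even. For each pair $\{s_a,s_b\}$, choose $j$ in \eqref{eq:angle} with $\cos(2\pi j/m)\leq0$, and let $c_{ab}$ be the cosine of the corresponding angle. Since all $q_s>1$, we have $0<c_{ab}^2<1/2$.

Let $K$ be a separable Hilbert space of dimension $k$. For a partial isometry $T$ of $K$, define an operator on $K^3$ by
\[
M(T)=\begin{pmatrix}1&c_{12}&c_{13}\\ c_{12}&1&c_{23}T\\ c_{13}&c_{23}T^*&1\end{pmatrix}.
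\]
Any three angles in $(\pi/4,\pi/2]$ are the sides of a non-degenerate spherical triangle. Hence the scalar matrices $M(0)$ and $M(1)$ are positive definite. It follows that $M(T)$ is positive and invertible whenever $T$ is close enough in norm to an orthogonal projection.

For such a $T$, equip $K^3$ with the inner product defined by $M(T)$. Let $p_a$ be the orthogonal projection onto the $a$-th copy of $K$, and set $u_a=1-2p_a$. The principal angles between the copies $a$ and $b$ all have cosine $c_{ab}$, except that the angle $\pi/2$ may also occur for the pair $\{2,3\}$. The latter contributes the eigenvalue $-1$ to $u_2u_3$, which is allowed. By Proposition~\ref{prop:involutions} we obtain a unitary module.

An operator commuting with the $p_a$ acts on the three copies by operators $R_1,R_2,R_3$. The restrictions of $p_1$ to the second and third copies are non-zero scalars, so $R_1=R_2=R_3$. The restrictions of $p_2$ to the third copy and of $p_3$ to the second show that $R_1$ commutes with $T$ and $T^*$. The module is thus irreducible as soon as $T$ is.

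Choose a unitary $Z$ of $K$ close to $1$, with a unit vector $\xi$ such that the vectors $(Z^*)^l\xi$, $l\geq0$, span a dense subspace. For instance, take multiplication by the variable on $L^2$ of a suitable probability measure on a short arc around $1$. Let $Q$ be the projection onto $\xi^\perp$, and set $T=ZQ$. The algebra generated by $T$ and $T^*$ contains the projection $1-T^*T$ onto $\CC\xi$. Moreover $\xi$ is cyclic for $T^*$, because $T^*-Z^*$ has range $\CC\xi$. Hence $T$ is irreducible.
\end{proof}

\subsection{Examples}

\begin{example}\label{ex:threshold}
Let $n=3$ and $3\leq m_i<\infty$, and write $\theta_i=\theta_1(s_i,s_{i+1})$. Let $\mu_i$ be the two-dimensional module of angle $\theta_i$. For this local type, the inequalities \eqref{eq:horn} read
\[
\theta_i\leq\theta_{i+1}+\theta_{i+2}\quad(i\in\ZZ/3),
\qquad\theta_1+\theta_2+\theta_3\leq\pi.
\]
The geometric form of \cite{CLT} has diagonal entries $1$ and off-diagonal entries $-\cos\theta_i$. It is positive definite exactly when the last inequality fails.
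\end{example}

\begin{example}
Let $(W,S)$ have type $\widetilde A_2$. By \cite{CLT}, the geometric module is unitary and irreducible, of dimension $3$. Its dimension is odd, so it is of the second kind. Each $u_iu_{i+1}$ has three distinct eigenvalues, and $N(\alpha)=1$. The complex curve $\mathcal M_\alpha$ therefore yields a one-parameter family of representations with $\dim\mathcal H^B=3$, from its $\dagger$-fixed points, and a two-parameter family with $\dim\mathcal H^B=6$, from the other points. For $\mathrm{SL}_3$ over a local field, these dimensions match the representations induced from maximal and from minimal parabolic subgroups respectively.
\end{example}

\begin{thebibliography}{99}

\bibitem{AW} S.~Agnihotri and C.~Woodward, Eigenvalues of products of unitary matrices and quantum Schubert calculus, \emph{Math. Res. Lett.} 5 (1998), 817--836.

\bibitem{BM} D.~Barbasch and A.~Moy, A unitarity criterion for $p$-adic groups, \emph{Invent. Math.} 98 (1989), 19--37.

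\bibitem{Belkale} P.~Belkale, Local systems on $\mathbb P^1-S$ for $S$ a finite set, \emph{Compositio Math.} 129 (2001), 67--86.

\bibitem{Biquard} O.~Biquard, Fibr\'es paraboliques stables et connexions singuli\`eres plates, \emph{Bull. Soc. Math. France} 119 (1991), 231--257.

\bibitem{BGH} I.~Biswas, O.~Garc\'ia-Prada and J.~Hurtubise, Pseudo-real principal $G$-bundles over a real curve, \emph{J. Lond. Math. Soc.} 93 (2016), 47--64.

\bibitem{CLT} P.-E.~Caprace, A.~Lou\'e and A.~Thom, Metric structure in Hecke-induced modules for groups acting on buildings, arXiv:2611.30901.

\bibitem{CKL} M.~Caspers, M.~Klisse and N.~S.~Larsen, Graph product Khintchine inequalities and Hecke $C^*$-algebras: Haagerup inequalities, (non)simplicity, nuclearity and exactness, \emph{J. Funct. Anal.} 280 (2021), 108795.

\bibitem{Chen} Z.~Chen, Quiver data of representations of Hecke algebras and Coxeter groups, arXiv:2607.25224.

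\bibitem{EOR} P.~Etingof, A.~Oblomkov and E.~Rains, Generalized double affine Hecke algebras of rank 1 and quantized del Pezzo surfaces, \emph{Adv. Math.} 212 (2007), 749--796.

\bibitem{ER} P.~Etingof and E.~Rains, New deformations of group algebras of Coxeter groups, \emph{Int. Math. Res. Not.} 2005, no.~10, 635--646.

\bibitem{FW} E.~Falbel and R.~Wentworth, Eigenvalues of products of unitary matrices and Lagrangian involutions, \emph{Topology} 45 (2006), 65--99.

\bibitem{FH} W.~Feit and G.~Higman, The nonexistence of certain generalized polygons, \emph{J. Algebra} 1 (1964), 114--131.

\bibitem{GP} M.~Geck and G.~Pfeiffer, \emph{Characters of finite Coxeter groups and Iwahori--Hecke algebras}, Oxford University Press, 2000.

\bibitem{MS} V.~B.~Mehta and C.~S.~Seshadri, Moduli of vector bundles on curves with parabolic structures, \emph{Math. Ann.} 248 (1980), 205--239.

\bibitem{Muic} G.~Mui\'c, The unitary dual of $p$-adic $G_2$, \emph{Duke Math. J.} 90 (1997), 465--493.

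\bibitem{NS} M.~S.~Narasimhan and C.~S.~Seshadri, Stable and unitary vector bundles on a compact Riemann surface, \emph{Ann. of Math.} 82 (1965), 540--567.

\bibitem{OS} L.~O'Shea and R.~Sjamaar, Moment maps and Riemannian symmetric pairs, \emph{Math. Ann.} 317 (2000), 415--457.

\bibitem{SallyTadic} P.~Sally and M.~Tadi\'c, Induced representations and classifications for $\mathrm{GSp}(2,F)$ and $\mathrm{Sp}(2,F)$, \emph{M\'em. Soc. Math. France} 52 (1993), 75--133.

\bibitem{Simpson} C.~Simpson, Harmonic bundles on noncompact curves, \emph{J. Amer. Math. Soc.} 3 (1990), 713--770.

\bibitem{Tadic} M.~Tadi\'c, Classification of unitary representations in irreducible representations of general linear group (non-Archimedean case), \emph{Ann. Sci. \'Ecole Norm. Sup.} 19 (1986), 335--382.

\end{thebibliography}

\end{document}
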